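\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ave}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title{Two-weight estimates for product fractional integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B25, 42B35, 47G40}
\keywords{fractional integrals, multi-parameter analysis, two-weight inequalities, sharp weighted bounds}

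\begin{document}

\begin{abstract}
We characterize the pairs of measures for which a product fractional integral, with any number of parameters, maps $L^p(\sigma)$ to $L^q(\omega)$ when $1<p<q<\infty$. The criterion is a Muckenhoupt condition with tails, and no doubling or product structure is assumed. We also characterize the pairs that are admissible for the strong fractional maximal operator. As an application, we find the exact growth of both operator norms in the one-weight case: the power of the characteristic is the same as in one parameter, and further parameters only cost logarithms. On the other hand, the one-tailed conditions of the one-parameter theory do not control the product fractional integral.
\end{abstract}

\maketitle

\section{Introduction}

On $\R^d=\R^{d_1}\times\dots\times\R^{d_n}$, with points $x=(x^1,\dots,x^n)$, consider the kernel
\begin{equation}\label{eq:kernel}
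  K(x,y):=\prod_{i=1}^n k_i(|x^i-y^i|).
\end{equation}
Here each $k_i\colon(0,\infty)\to(0,\infty)$ is continuous and nonincreasing, $k_i(t)\le Dk_i(2t)$ for some constant $D$, and $k_i(0):=k_i(0+)\in(0,\infty]$. The main example is $k_i(t)=t^{\alpha_i-d_i}$ with $0<\alpha_i<d_i$. A rectangle is a product $R=Q^1\times\dots\times Q^n$ of half-open axes-parallel cubes $Q^i\subset\R^{d_i}$, and we put
$$
  K(R):=\prod_{i=1}^n k_i(\ell(Q^i)),\qquad
  K_R(x):=\prod_{i=1}^n k_i\big(\ell(Q^i)+\dist(x^i,Q^i)\big).
$$
Thus $K_R$ is a bump of height $K(R)$ on $R$, with a tail in each of the $n$ variables. For a measure $\sigma$ and $f\ge0$, the product fractional integral and the strong fractional maximal function are
$$
  T(f\sigma)(y):=\int K(x,y)f(x)\ud\sigma(x),\qquad
  M(f\sigma)(y):=\sup_{R\colon y\in\operatorname{int}R}K(R)\int_R f\ud\sigma.
$$
Given locally finite Borel measures $\sigma$ and $\omega$, let $\|T\|$ be the best constant in
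$$
\|T(f\sigma)\|_{L^q(\omega)}\le C\|f\|_{L^p(\sigma)},
$$
and define $\|M\|$ in the same way. The two-weight problem asks when these constants are finite.

For $n=1$ it was solved by Sawyer \cite{Sa1,Sa3} in terms of testing conditions. If $p<q$, there are simpler criteria, in which one of the two measures is integrated against the tail of $K_R$. They are due to Gabidzashvili and Kokilashvili \cite{GK} for $T$ (see also \cite{SWh}) and to Wheeden \cite{Wh} for $M$.

For $n\ge2$, characterizations are known under structural assumptions: one of the weights is a tensor product \cite{KM}, or the measures are reverse doubling \cite{SW1,TY}. Sawyer and Wang \cite{SW1} introduced tailed conditions in this setting and showed that the condition without tails is not sufficient in general. They obtained sufficient bump conditions in \cite{SW2}. The related problem for the two-dimensional Hardy operator was solved by Sawyer \cite{Sa2}, and Stepanov and Ushakova \cite{SU} found that only one of his three conditions is needed when $p<q$. As far as we know, no characterization for $T$ or $M$ with general measures has been available for any $n\ge2$. We give one for all $n$ and all $p<q$.

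For $S\subset[n]:=\{1,\dots,n\}$, let $K_R^S(x):=K_R(x)\prod_{i\in S}1_{Q^i}(x^i)$ be the bump with its tails removed in the variables $i\in S$. Define
$$
  \calA:=\sup_R\frac{\|K_R\|_{L^{p'}(\sigma)}\|K_R\|_{L^q(\omega)}}{K(R)},\qquad
  \calA_S:=\sup_R\frac{\|K_R^S\|_{L^{p'}(\sigma)}\|K_R^{S^c}\|_{L^q(\omega)}}{K(R)}.
$$

\begin{thm}\label{thm:T}
Let $1<p<q<\infty$. For all locally finite Borel measures $\sigma$ and $\omega$ we have
$$
  \|T\|\sim\calA\sim\max_{S\subset[n]}\calA_S.
$$
\end{thm}

\begin{thm}\label{thm:M}
Under the same assumptions,
$$
  \|M\|\sim\calA_{[n]}=\sup_R\sigma(R)^{1/p'}\|K_R\|_{L^q(\omega)}.
$$
\end{thm}

For $n=1$ these are the classical criteria. For $n\ge2$, the mixed conditions $\calA_S$, where each measure carries some of the tails, are needed: Proposition \ref{prop:counter} shows that $\calA_\varnothing+\calA_{[n]}$ does not control $\|T\|$. The case $p=q$ is of a different nature already for $n=1$, and we make no claims about it.

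Since these theorems identify the norms up to constants, they also lead to sharp one-weight bounds. Let
\begin{equation}\label{eq:balanced}
  k_i(t)=t^{\alpha_i-d_i},\qquad \frac{\alpha_i}{d_i}=\frac1p-\frac1q,\qquad
  [w]:=\sup_R\ave{w^q}_R^{1/q}\ave{w^{-p'}}_R^{1/p'},
\end{equation}
where $\ave{\cdot}_R$ denotes the Lebesgue average over $R$. For $n=1$, Lacey, Moen, P\'erez and Torres \cite{LMPT} proved that the optimal powers of $[w]$ are $1+p'/q$ for $M$ and $1+\max(p'/q,q/p')$ for $T$. Iterating their estimates multiplies both powers by $n$; compare \cite{SW1}. It turns out that the powers do not grow with $n$ at all.

\begin{thm}\label{thm:oneweight}
Let $1<p<q<\infty$ and assume \eqref{eq:balanced}. If $[w]<\infty$, then
\begin{align*}
  \|M\|_{L^p(w^p)\to L^q(w^q)}&\lesssim [w]^{1+\frac{p'}{q}}\big(\log(e+[w])\big)^{\frac{n-1}{q}},\\
  \|T\|_{L^p(w^p)\to L^q(w^q)}&\lesssim [w]^{1+\max(\frac{p'}{q},\frac{q}{p'})}\big(\log(e+[w])\big)^{\frac{n-1}{\min(q,p')}}.
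\end{align*}
Each estimate can be reversed along a sequence of weights with $[w]\to\infty$.
\end{thm}

The logarithms count the rectangles in a hyperbolic family. Lerner \cite{Le} recently used such a family to obtain the lower bound $[w]_{A_2}\sqrt{\log[w]_{A_2}}$ for the strong maximal operator in the plane. This is what the first formula formally gives for $n=p=q=2$.

Our argument resembles the treatment of exotic Calder\'on--Zygmund operators by Hyt\"onen, Li, Martikainen and Vuorinen \cite{HLMV}. They sort rectangles by eccentricity, estimate each class by one-parameter means, and sum over the classes using a decay factor. This factor is provided by the kernel and, in the borderline case, improved with the help of the weight. The kernel \eqref{eq:kernel} has no such factor. We obtain one by measuring the sides of a rectangle with the marginals of $f^p\ud\sigma$ instead of Lebesgue measure. Splitting according to the mass of the function is the device of Christ and Kiselev \cite{CK}. Each shape then admits an elementary estimate, and the gap between $p$ and $q$ produces exponential decay in the shape. In the one-weight case we extract a second decay factor from the weight, which depends on the product of the $n$ complexities (Lemma \ref{lem:decay}).

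\section{Product kernels and their tails}

Throughout, $1<p<q<\infty$ and $\eta:=1/p-1/q$. Implicit constants depend only on $p$, $q$, $D$ and the dimensions. We write $\N=\{0,1,\dots\}$ and use the convention $0\cdot\infty=0$. When working in a single factor we drop the index $i$ and write $k(Q)$ and $k_Q$ for the corresponding factors of $K(R)$ and $K_R$.

\begin{lem}\label{lem:tails}
Let $R$ be a rectangle and $x,y\in\R^d$.
\begin{enumerate}
\item Every rectangle $R'\supset R\cup\{x\}$ satisfies $K(R')\lesssim K_R(x)$.
\item Some rectangle $R'\supset R$ with $x\in\operatorname{int}R'$ satisfies $K(R')\gtrsim K_R(x)$.
\item We have $K(x,y)\gtrsim K_R(x)K_R(y)/K(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to consider one factor. Put $r(x):=\ell(Q)+\dist(x,Q)$. If $Q'\supset Q\cup\{x\}$, then $r(x)\lesssim\ell(Q')$, which gives (1). For (2), take the cube concentric with $Q$ and of side length $2r(x)$. Finally, $|x-y|\lesssim\max(r(x),r(y))$ and $k_Q\le k(Q)$, so that
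$$
  k(|x-y|)\gtrsim\min(k_Q(x),k_Q(y))\ge k_Q(x)k_Q(y)/k(Q).\qedhere
$$
\end{proof}

This already gives the lower bounds in Theorems \ref{thm:T} and \ref{thm:M}.

\begin{prop}\label{prop:necessity}
We have $\max_S\calA_S\le\calA\lesssim\|T\|$ and $\calA_{[n]}\lesssim\|M\|$.
\end{prop}

\begin{proof}
The first inequality is clear. By Lemma \ref{lem:tails}(3),
$$
  \|T(f\sigma)\|_{L^q(\omega)}\gtrsim K(R)^{-1}\|K_R\|_{L^q(\omega)}\int K_Rf\ud\sigma,
$$
and we take the supremum over $\|f\|_{L^p(\sigma)}\le1$. By Lemma \ref{lem:tails}(2), we have $M(1_R\sigma)\gtrsim\sigma(R)K_R$, which gives the last claim.
\end{proof}

For the upper bounds we pass to finite models.

\begin{defn}
A \emph{finite grid} in $\R^{d_i}$ consists of a cube, its \emph{root}, and all its dyadic subcubes down to a fixed generation. The smallest cubes are its \emph{leaves}. For $x,y$ in the root, $Q(x,y)$ is the smallest cube of the grid that contains both points.

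For a product $\calD$ of $n$ finite grids, let $T^{\calD}$ be the operator with kernel
$$
K^{\calD}(x,y):=\prod_{i=1}^n k_i\big(Q(x^i,y^i)\big)
$$
for $x,y$ in the product of the roots, and zero otherwise. Let $M^{\calD}(f\sigma):=\max_{R\in\calD}1_RK(R)\int_Rf\ud\sigma$.
\end{defn}

\begin{lem}\label{lem:finite}
We have $\|T\|\lesssim\sup_{\calD}\|T^{\calD}\|$ and $\|M\|\lesssim\sup_{\calD}\|M^{\calD}\|$.
\end{lem}

\begin{proof}
We use the one-third trick (see e.g.\ \cite{HLP}): there are $3^{d_i}$ dyadic lattices in $\R^{d_i}$ such that every cube $Q$ lies in a cube $Q'$ of one of them with $\ell(Q')\le6\ell(Q)$.

By monotone convergence, it suffices to estimate $T$ with $x,y$ restricted to a bounded set and $k_i(t)$ replaced by $k_i(\epsilon+t)$, where $\epsilon$ is a power of two. The points $x^i,y^i$ lie in a cube $Q'$ of one of the lattices with $\epsilon\le\ell(Q')\le12(\epsilon+|x^i-y^i|)$. In particular, $k_i(\epsilon+|x^i-y^i|)\lesssim k_i(Q')$. Choose a power of two $L$ that exceeds all these side lengths and the diameter of the bounded set. In each lattice at most $2^{d_i}$ cubes of side $L$ meet the projection of this set. Take them as roots, with leaves of side $\epsilon$. Then the truncated kernel is dominated by a sum of boundedly many kernels $K^{\calD}$.

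Similarly, $M$ is dominated by boundedly many maximal operators over products of lattices. By monotone convergence we may restrict each of them to finitely many rectangles, and these belong to boundedly many products of finite grids.
\end{proof}

\section{Dyadic representation adapted to a measure}

We order the leaves of a finite grid lexicographically, so that the leaves inside any cube of the grid form an interval. Sets of leaves are identified with their unions. The following version of the splitting in \cite{CK} allows the measure to have atoms.

\begin{lem}\label{lem:median}
Let $\mu$ be a measure on a nonempty finite totally ordered set $Z$. There are families $\calE_j$, $j\in\N$, each consisting of pairwise disjoint nonempty intervals $E$ with marked points $z_E\in E$, such that:
\begin{enumerate}
\item $\mu(E)\le2^{-j}\mu(Z)$ for $E\in\calE_j$.
\item If $a\le b$, then some $E\in\bigcup_j\calE_j$ contains $a,b$ and satisfies $a\le z_E\le b$.
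\item Let $\calE_j^*:=\calE_j\cup\{\{z_E\}\colon E\in\calE_j\}$. Every interval $J\subset Z$ is a union of sets from the families $\calE_j^*$, with at most six sets taken from each.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\calE_0:=\{Z\}$. For $E\in\calE_j$, let $z_E$ be the least $z\in E$ with $\mu(\{a\in E\colon a\le z\})\ge\mu(E)/2$. The children of $E$ are the nonempty sets among $\{a\in E\colon a<z_E\}$ and $\{a\in E\colon a>z_E\}$, and all the children together form $\calE_{j+1}$. This gives (1). The process terminates, and every point is eventually marked. For (2), take the last interval that contains both $a$ and $b$.

For (3), call $E$ cut if it meets both $J$ and $Z\setminus J$. A cut interval contains an endpoint of $J$, so each generation has at most two of them. Now $J$ is the union of the maximal intervals $E\subset J$ and of the points $z_E\in J$ with $E$ cut. A maximal interval is either $Z$ or a child of a cut interval, so there are at most four of them in each generation.
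\end{proof}

We apply this twice: first to find a centre, and then to find a radius.

\begin{lem}\label{lem:onepar}
Let $\mu$ be a measure of mass at most one on the root of a finite grid. There are families $\calP_{j,j'}$, $j,j'\in\N$, of pairs $(E,Q)$, where $E$ is a union of leaves and $Q$ is a cube of the grid, with the following properties. For fixed $j,j'$, the sets $E$ are pairwise disjoint and $\mu(E)\le2^{-j-j'}$. Moreover, for all $x,y$ in the root,
$$
  k(Q(x,y))\lesssim\sum_{j,j'}\sum_{(E,Q)\in\calP_{j,j'}}1_E(x)1_E(y)\big[1_Q(x)k_Q(y)+k_Q(x)1_Q(y)\big].
$$
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:median} to the leaves, and let $G\in\calE_j$. Denote by $Q_0\supset\dots\supset Q_N=z_G$ the cubes of the grid that contain the marked leaf. For $x\in G$, put $\nu(x):=\max\{s\colon x\in Q_s\}$. Apply Lemma \ref{lem:median} again, now on $\{0,\dots,N\}$ with the image of $\mu|_G$ under $\nu$. For each resulting interval $F$ of generation $j'$, with marked point $s_F$, we place the pair
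$$
  (E,Q):=\big(\{x\in G\colon\nu(x)\in F\},\,Q_{s_F}\big)
$$
in $\calP_{j,j'}$. The disjointness and the bound for $\mu(E)$ are immediate.

Given $x$ and $y$, choose $G$ that contains both points and whose marked leaf lies weakly between their leaves. Since $Q(x,y)$ is an interval of leaves, it contains $z_G$. By symmetry we may assume that $\nu(x)\le\nu(y)$, and then $Q(x,y)=Q_{\nu(x)}$. Next choose $F$ that contains $\nu(x)$ and $\nu(y)$ and satisfies $\nu(x)\le s_F\le\nu(y)$. The corresponding pair has $x,y\in E$, $y\in Q$ and $Q(x,y)\supset Q\cup\{x\}$. Lemma \ref{lem:tails}(1) gives $k(Q(x,y))\lesssim k_Q(x)1_Q(y)$.
\end{proof}

Taking products, we dominate the kernel by rank-one pieces that are sorted by their shape with respect to a given measure. For $j\in\N^n$ we write $j_{\max}:=\max_ij_i$.

\begin{thm}\label{thm:rep}
Let $\calD$ be a product of finite grids and let $\mu$ be a measure on $\R^d$ of mass at most one. There are families $\calP_{j,j'}$, $j,j'\in\N^n$, of pairs $(E,R)$ with $R\in\calD$ such that
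$$
  K^{\calD}(x,y)\lesssim\sum_{S\subset[n]}\sum_{j,j'\in\N^n}\sum_{(E,R)\in\calP_{j,j'}}
  1_E(x)1_E(y)\frac{K_R^S(x)K_R^{S^c}(y)}{K(R)}.
$$
For fixed $j,j'$, the sets $E$ are pairwise disjoint and $\mu(E)\le2^{-(j+j')_{\max}}$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:onepar} in each factor to the corresponding marginal of $\mu$, and let $\calP_{j,j'}$ consist of the pairs $(\prod_iE^i,\prod_iQ^i)$ with $(E^i,Q^i)$ of generation $(j_i,j_i')$. The measure of $\prod_iE^i$ is at most the marginal measure of any of its sides. Since $1_Q=1_Qk_Q/k(Q)$, multiplying out the $n$ inequalities gives the stated bound.
\end{proof}

\section{Two-weight estimates}

The decay comes from the following observation. Suppose that $\|f\|_{L^p(\sigma)}=1$, and that $\calG$ is a family of sets with overlap at most $2^n$ and $\int_Ef^p\ud\sigma\le2^{-m}$ for all $E\in\calG$. Then
\begin{equation}\label{eq:gain}
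  \Big(\sum_{E\in\calG}\|1_Ef\|_{L^p(\sigma)}^q\Big)^{1/q}
  \le\Big(2^{-m(q/p-1)}\sum_{E\in\calG}\|1_Ef\|_{L^p(\sigma)}^p\Big)^{1/q}\lesssim2^{-\eta m}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:T}]
By Proposition \ref{prop:necessity} and Lemma \ref{lem:finite}, it remains to prove that $\|T^{\calD}\|\lesssim\sum_S\calA_S$. Let $f,g\ge0$ with $\|f\|_{L^p(\sigma)}=\|g\|_{L^{q'}(\omega)}=1$, and apply Theorem \ref{thm:rep} to $\ud\mu=f^p\ud\sigma$. For each pair $(E,R)$, H\"older's inequality gives
$$
  \frac1{K(R)}\int_EK_R^Sf\ud\sigma\int_EK_R^{S^c}g\ud\omega
  \le\calA_S\|1_Ef\|_{L^p(\sigma)}\|1_Eg\|_{L^{q'}(\omega)}.
$$
We sum over $\calP_{j,j'}$ using H\"older's inequality with exponents $q$ and $q'$. The factor involving $g$ is at most one by disjointness, and \eqref{eq:gain} applies to the factor involving $f$. Thus
$$
  \int T^{\calD}(f\sigma)g\ud\omega\lesssim\sum_S\calA_S\sum_{j,j'\in\N^n}2^{-\eta(j+j')_{\max}}\lesssim\sum_S\calA_S.\qedhere
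$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
It remains to prove that $\|M^{\calD}\|\lesssim\calA_{[n]}$. Let $f\ge0$ with $\|f\|_{L^p(\sigma)}=1$. In each factor, apply Lemma \ref{lem:median} to the leaves and the marginal of $f^p\ud\sigma$. For $j\in\N^n$, let $\calG_j$ consist of the products $E=\prod_iE^i$, where $E^i$ belongs to the family $\calE^*_{j_i}$ of the $i$th factor. Then $\calG_j$ has overlap at most $2^n$, and $\int_Ef^p\ud\sigma\le2^{-j_{\max}}$ for $E\in\calG_j$. Denote by $R(E)$ the smallest rectangle of $\calD$ that contains $E$.

Let $y\in R\in\calD$. By Lemma \ref{lem:median}(3), $R$ is a union of sets $E$, with at most $6^n$ of them taken from each $\calG_j$. These satisfy $R(E)\subset R$, and so $K(R)\lesssim K_{R(E)}(y)$ by Lemma \ref{lem:tails}(1). Hence
$$
  M^{\calD}(f\sigma)(y)\lesssim\sum_{j\in\N^n}\Big(\sum_{E\in\calG_j}\Big[K_{R(E)}(y)\int_Ef\ud\sigma\Big]^q\Big)^{1/q}.
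$$
Moreover,
$$
  \|K_{R(E)}\|_{L^q(\omega)}\int_Ef\ud\sigma\le\|K_{R(E)}\|_{L^q(\omega)}\,\sigma(R(E))^{1/p'}\|1_Ef\|_{L^p(\sigma)}\le\calA_{[n]}\|1_Ef\|_{L^p(\sigma)}.
$$
By \eqref{eq:gain}, we conclude that $\|M^{\calD}(f\sigma)\|_{L^q(\omega)}\lesssim\calA_{[n]}\sum_j2^{-\eta j_{\max}}\lesssim\calA_{[n]}$.
\end{proof}

\section{One-weight estimates}

We now assume \eqref{eq:balanced} and put $\sigma:=w^{-p'}$, $\omega:=w^q$ and $\kappa:=1/p'+1/q$. The norms in Theorem \ref{thm:oneweight} are then $\|M\|$ and $\|T\|$, and $K(R)=|R|^{-\kappa}$. For all measurable sets $E$ and rectangles $R$ we have
\begin{equation}\label{eq:twosided}
  |E|^\kappa\le\sigma(E)^{1/p'}\omega(E)^{1/q},\qquad
  \sigma(R)^{1/p'}\omega(R)^{1/q}\le[w]\,|R|^\kappa.
\end{equation}
The first estimate is H\"older's inequality with exponents $\kappa p'$ and $\kappa q$. In particular, $[w]\ge1$.

Fix a rectangle $R=\prod_iQ^i$. For $h\in\N^n$ we define, using concentric dilations,
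$$
  R_h:=\prod_{i=1}^n2^{h_i}Q^i,\qquad P_h:=\prod_{i=1}^n\big(2^{h_i}Q^i\setminus2^{h_i-1}Q^i\big),\qquad V(h):=\prod_{i=1}^n(1+h_i).
$$
The sets $P_h\subset R_h$ are pairwise disjoint and $|P_h|\sim|R_h|$. We will use the elementary count
\begin{equation}\label{eq:count}
  \#\{h\in\N^n\colon V(h)\le t\}\sim t\,(\log(e+t))^{n-1},\qquad t\ge1.
\end{equation}

Let $S\subset[n]$, and let $h,h'\in\N^n$ be supported in $S^c$ and $S$, respectively. Put
$$
  a_{h,h'}:=|R_{h+h'}|^{-\kappa}\sigma(R_h)^{1/p'}\omega(R_{h'})^{1/q}.
$$
Clearly $a_{h,h'}\le[w]$. The next lemma improves this for large complexities.

\begin{lem}\label{lem:decay}
For every integer $m\ge1$ we have
$$
  a_{h,h'}\lesssim_m[w]\bigg(\frac{[w]}{V(h')^{1/p'}V(h)^{1/q}}\bigg)^m.
$$
\end{lem}

\begin{proof}
We connect $R_h$ to $R_{h'}$ through $m$ randomly chosen sets $P_c$. Let $g:=h+h'$ and $s_i:=\lfloor g_i/m\rfloor$. For $1\le l\le m$, the integer interval $J_{i,l}:=[(l-1)s_i,ls_i]$ has at least $(1+g_i)/m$ elements. Choose $c_1,\dots,c_m\in\N^n$ with all coordinates independent, where $c_{l,i}$ is uniformly distributed in $J_{i,l}$ if $i\in S$, and in $g_i-J_{i,l}$ if $i\notin S$. Set $c_0:=h$ and $c_{m+1}:=h'$. Then $c_{l,i}$ is nondecreasing in $l$ for $i\in S$ and nonincreasing in $l$ for $i\notin S$.

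Define $U_0:=R_h$, $U_{m+1}:=R_{h'}$, and $U_l:=P_{c_l}$ for $1\le l\le m$. For $0\le l\le m$, let $W_l:=R_c$, where $c$ agrees with $c_{l+1}$ on $S$ and with $c_l$ on $S^c$. By monotonicity, $W_l\supset U_l\cup U_{l+1}$. Comparing side lengths in each factor, we also see that
$$
  \prod_{l=0}^m|W_l|=|R_g|\prod_{l=1}^m|R_{c_l}|.
$$
We apply the first inequality of \eqref{eq:twosided} to $U_1,\dots,U_m$, and the second one to $W_0,\dots,W_m$. This gives
\begin{equation}\label{eq:chain}
\begin{split}
  a_{h,h'}&\lesssim_m\prod_{l=0}^m|W_l|^{-\kappa}\sigma(U_l)^{1/p'}\omega(U_{l+1})^{1/q}\\
  &\le[w]^{m+1}\prod_{l=1}^m\Big(\frac{\sigma(U_l)}{\sigma(W_l)}\Big)^{1/p'}\Big(\frac{\omega(U_l)}{\omega(W_{l-1})}\Big)^{1/q},
\end{split}
\end{equation}
where we discarded the ratios involving $U_0$ and $U_{m+1}$, which are at most one.

The rectangle $W_l$ does not depend on the $S$-coordinates of $c_l$. As these coordinates vary, $U_l$ runs through at least $V(h')/m^n$ disjoint subsets of $W_l$. Likewise, $W_{l-1}$ does not depend on the $S^c$-coordinates of $c_l$. Therefore
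$$
  \mathbb E\,\frac{\sigma(U_l)}{\sigma(W_l)}\le\frac{m^n}{V(h')},\qquad
  \mathbb E\,\frac{\omega(U_l)}{\omega(W_{l-1})}\le\frac{m^n}{V(h)}.
$$
By Markov's inequality, there is a choice of $c_1,\dots,c_m$ for which all $2m$ ratios are at most $4m$ times these bounds. We insert this choice into \eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:oneweight}]
If $K_R^S(x)\ne0$, then there is an $h$ supported in $S^c$ with $x\in R_h$ and $K_R(x)\lesssim|R_h|^{-\kappa}$. Hence
$$
  \|K_R^S\|_{L^{p'}(\sigma)}^{p'}\lesssim\sum_h|R_h|^{-\kappa p'}\sigma(R_h),\qquad
  \|K_R^{S^c}\|_{L^q(\omega)}^q\lesssim\sum_{h'}|R_{h'}|^{-\kappa q}\omega(R_{h'}),
$$
where $h$ and $h'$ are supported in $S^c$ and $S$, respectively.

Suppose that either $q\le p'$ or $S=[n]$; in the latter case only $h=0$ occurs. In both cases the $\ell^{p'}$ norm in $h$ is at most the $\ell^q$ norm, and $V(h')^{1/p'}V(h)^{1/q}\ge V(h+h')^{1/p'}$. We use $|R||R_{h+h'}|=|R_h||R_{h'}|$, the bound $a_{h,h'}\le[w]$, and Lemma \ref{lem:decay} with $mq\ge2p'$. This yields
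$$
  \bigg(\frac{\|K_R^S\|_{L^{p'}(\sigma)}\|K_R^{S^c}\|_{L^q(\omega)}}{K(R)}\bigg)^q
  \lesssim\sum_{h,h'}a_{h,h'}^q
  \lesssim[w]^q\sum_{g\in\N^n}\min\Big(1,\frac{[w]^{p'}}{V(g)}\Big)^2.
$$
Splitting the last sum dyadically according to $V(g)/[w]^{p'}$ and using \eqref{eq:count}, we obtain
$$
  \calA_S\lesssim[w]^{1+\frac{p'}q}\big(\log(e+[w])\big)^{\frac{n-1}q}.
$$
The estimate for $M$ now follows from Theorem \ref{thm:M}. The estimate for $T$ with $q\le p'$ follows from Theorem \ref{thm:T}. If $q>p'$, we pass to the adjoint. This replaces $(p,q,w)$ by $(q',p',w^{-1})$ and changes neither $\eta$ nor $[w]$.
\end{proof}

\section{Counterexample to one-tailed estimates and sharpness}

We first show that the mixed conditions cannot be left out of Theorem \ref{thm:T}.

\begin{prop}\label{prop:counter}
Let $n=2$, $d_1=d_2=1$ and $k_1(t)=k_2(t)=t^{-\beta}$ with $0<\beta<1$. For every integer $N\ge1$ there are measures $\sigma$ and $\omega$ with
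$$
  \calA_{[2]}\lesssim_\beta N^{1/q},\qquad\calA_\varnothing\lesssim_\beta N^{1/p'},\qquad\|T\|\ge N^{1/q+1/p'}.
$$
\end{prop}

\begin{proof}
Take
$$
  \sigma:=\sum_{b=1}^N2^{b\beta p'}\delta_{(0,2^b)},\qquad\omega:=\sum_{a=1}^N2^{a\beta q}\delta_{(2^a,0)}.
$$
Suppose that $\sigma(R)>0$, and let $b$ be the largest index with $(0,2^b)\in R$. Then $\sigma(R)^{1/p'}\lesssim_\beta2^{b\beta}$ and $K_R(2^a,0)\le2^{-a\beta}2^{-b\beta}$. Thus $\sigma(R)^{1/p'}\|K_R\|_{L^q(\omega)}\lesssim_\beta N^{1/q}$. The estimate for $\calA_\varnothing$ is symmetric.

Now let $f(0,2^b):=2^{-b\beta(p'-1)}$. Then $\|f\|_{L^p(\sigma)}=N^{1/p}$ and $T(f\sigma)(2^a,0)=N2^{-a\beta}$, so that $\|T(f\sigma)\|_{L^q(\omega)}=N^{1+1/q}$.
\end{proof}

It remains to construct the extremal weights. As in the counterexample of \cite{HLMV}, we test on eccentric rectangles. Here a single weight has to be extremal on all the rectangles of a hyperbolic family at once, and we obtain it as an infimum of tensor products.

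\begin{proof}[Proof of the sharpness in Theorem \ref{thm:oneweight}]
Let $Q$ be the unit cube of $\R^{d_i}$ centred at the origin. For a real number $H\ge1$, define
$$
  v_H:=1\text{ on }Q,\qquad v_H:=H^{-1}2^{-d_i\min(s,H)}\text{ on }2^sQ\setminus2^{s-1}Q,\quad s\ge1.
$$
We claim that every cube $Q'$ satisfies
\begin{equation}\label{eq:A1}
  \ave{v_H}_{Q'}\lesssim H\inf_{Q'}v_H.
\end{equation}
Let $s\ge0$ be minimal with $Q'\subset2^sQ$. Then $H\inf_{Q'}v_H\ge2^{-d_i\min(s,H)}$. If $s\le1$ or $Q'$ does not meet $2^{s-2}Q$, then $v_H\lesssim2^{-d_i\min(s,H)}$ on $Q'$, and \eqref{eq:A1} follows. Otherwise $\ell(Q')\gtrsim2^s$, and \eqref{eq:A1} follows from
$$
  \int_{2^sQ}v_H\le1+\frac1H\sum_{r=1}^s2^{d_i(r-\min(r,H))}\lesssim2^{d_i(s-\min(s,H))}.
$$

For large $A$, let $H$ now range over the vectors in $[1,\infty)^n$ with $\prod_iH_i=A$, and put
$$
  \sigma_H(x):=\prod_{i=1}^nv_{H_i}(x^i),\qquad\sigma:=\inf_H\sigma_H,\qquad w:=\sigma^{-1/p'}.
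$$
By \eqref{eq:A1}, every rectangle $R'$ satisfies
$$
\ave{\sigma}_{R'}\le\inf_H\ave{\sigma_H}_{R'}\lesssim A\inf_H\inf_{R'}\sigma_H=A\inf_{R'}\sigma.
$$
Since $\ave{w^q}_{R'}^{1/q}\le(\inf_{R'}\sigma)^{-1/p'}$, it follows that $[w]\lesssim A^{1/p'}$.

Let $R$ be the product of the unit cubes and let $f:=1_R$, so that $\|f\|_{L^p(w^p)}=1$. Consider $h\in\N^n$ with all $h_i\ge1$ and $\prod_ih_i\le A$. There is an admissible $H$ with $H_i\ge h_i$ for all $i$. Hence, almost everywhere on $P_h$, we have $\sigma\le(A|R_h|)^{-1}$ and $Mf\ge|R_h|^{-\kappa}$. As $\kappa q=1+q/p'$, this gives
$$
  \int_{P_h}(Mf)^qw^q\gtrsim|R_h|^{1-\kappa q}(A|R_h|)^{q/p'}=A^{q/p'}.
$$
By \eqref{eq:count}, there are $\sim A(\log A)^{n-1}$ such $h$. Therefore
$$
  \|M\|_{L^p(w^p)\to L^q(w^q)}\gtrsim A^{\frac1{p'}+\frac1q}(\log A)^{\frac{n-1}q}
  \gtrsim[w]^{1+\frac{p'}q}\big(\log(e+[w])\big)^{\frac{n-1}q}.
$$
Together with the upper bound, this also shows that $[w]\to\infty$ as $A\to\infty$.

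Finally, $K(R')\lesssim K(x,y)$ whenever $x,y\in R'$, and so $Mf\lesssim Tf$. Thus the same weights are extremal for $T$ when $q\le p'$. The case $q>p'$ follows by duality.
\end{proof}

\end{document}
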